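# The Drury–Arveson space has the reciprocal property exactly in dimensions at most six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ belong to the Drury–Arveson space $H^2_d$, with $\inf|f|>0$ on the ball. We prove that $1/f\in H^2_d$ if $d\le6$, and that this can fail for every $d\ge7$. We also solve Zhu's reciprocal problem for the spaces $A^p_\alpha$ for all $d$, all $\alpha$ and all $p>1$. For $p\le 1$ we solve it apart from at most one value of $\alpha$. The main tool is a variational formula for the norm of a zero-free function.

## 1. Introduction

Let $\mathbb B$ be the unit ball of $\mathbb C^d$ and $R=\sum z_j\partial_j$. For $0<p<\infty$ and $\gamma\in\mathbb R$ put
$$n=d-1,\qquad \delta(z)=1-|z|^2,\qquad d\lambda=\delta^{-d-1}d\mathrm{vol},\qquad d\mu=\delta^\gamma d\lambda .$$
Call an integer $K\ge1$ *admissible* if $Kp+\gamma>d$. The space $X=X^p_\gamma$ consists of the holomorphic $f$ with
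$$\|f\|^p=|f(0)|^p+\int_{\mathbb B}|\delta^KR^Kf|^p\,d\mu<\infty .$$
It does not depend on the admissible $K$. It is the space $A^p_\alpha$ of Zhao and Zhu [11], with $\alpha=\gamma-d-1$. The Drury–Arveson space $H^2_d$, with kernel $(1-\langle z,w\rangle)^{-1}$, equals $X^2_1$ with an equivalent norm.

The *reciprocal problem*, posed by K. Zhu (see [4]), asks whether $f\in X$ and $\inf|f|>0$ imply $1/f\in X$. Aleman, Perfekt, Richter, Sundberg and Sunkes [2, Question 7.1] asked a companion question for a class of spaces including $H^2_d$: if $F$ is in the space and $\operatorname{Re}F\ge0$, is $\log(1+F)$ in the space?

**Previous results.** For multipliers of $H^2_d$, the reciprocal property follows from the corona theorem of Costea, Sawyer and Wick [5]. Richter and Sunkes [7] proved it for Bloch functions in $H^2_d$, and [2, Theorem 7.2] is the analogue for logarithms.

The best results I know without extra hypotheses on $f$ are those of Cao, He and Zhang [4]. They obtain the reciprocal property when $\gamma+p>d$, when $\gamma\le0$ and $p\ge1$, and in $H^2_d$ for $d\le3$. For $H^2_4$ they reduce it to the finiteness of an integral. To my knowledge, no counterexample was known for any parameters.

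**Theorem A.**

1. If $d\le6$, $f\in H^2_d$ and $|f|\ge1$, then $1/f$ and $\log f$ belong to $H^2_d$, and $\|1/f\|\le C\|f\|$.
2. If $d\ge7$, there is $f\in H^2_d$ with $\operatorname{Re}f\ge1$ such that neither $1/f$ nor $\log f$ belongs to $H^2_d$.

This settles both questions for $H^2_d$ in every dimension.

**Theorem B.** Let $\mathcal F=\{f\in X:|f|\ge1\text{ on }\mathbb B\}$.

1. If $\gamma\le0$ or $\gamma+p>n/2$, then $1/f,\log f\in X$ for all $f\in\mathcal F$. If in addition $\gamma>0$, then $\|1/f\|\le C\|f\|$.
2. Let $\gamma>0$. Suppose that $\gamma+p<n/2$, or that $\gamma+p=n/2$ and $p>1$. Then $1/f\notin X$ and $\log f\notin X$ for all $f$ in a residual subset of $\mathcal F$.

Thus for $p>1$, the reciprocal property fails in $A^p_\alpha$ exactly when
$$-d-1<\alpha\le-p-\frac{d+3}2 .$$
On the disc it holds for all $p$ and $\alpha$. The one case I do not decide is $p\le1$ with $\gamma=n/2-p>0$.

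**The method.** Bahajji-El Idrissi, El-Fallah, Elmadani and Hanine [3, Theorem 2.2], building on formulas of Carleson, Richter–Sundberg and Aleman, write the weighted Dirichlet integral of an outer function as an integral of local infima. At each point, $\log|f|$ is compared with the best constant, and the discrepancy is measured through the exponential. They then estimate nonlinear operations on $f$ by applying the same operation to the competitor.

We carry this idea to higher smoothness by replacing the constants with polynomials. Define
$$\mathcal E(f,a)=\inf_{g\in\mathcal G_a}\ \sup_{D(a,L)}|f-g|,\qquad S(f)=\max_{|z|\le r_0}|f(z)|.$$
Here $D(a,L)$ is a Bergman ball, and $\mathcal G_a$ is a class of functions $ce^P$ with $\deg P<N$, defined in Section 2.

**Theorem C.** Let $\gamma>0$ and $\gamma+p>n/2$. There are $N$, $L$ and $r_0<1$, depending only on $d,p,\gamma$, such that
$$\|f\|^p\lesssim S(f)^p+\int\mathcal E(f,a)^p\,d\mu(a)\quad\text{for all holomorphic }f,\tag{1}$$
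$$\int\mathcal E(f,a)^p\,d\mu(a)\lesssim\|f\|^p\quad\text{for all zero-free }f\in X.\tag{2}$$

The proof uses decay of an excess by compactness, a scheme that goes back to De Giorgi. The counterexamples are modelled on Dahlberg's obstruction to composition in real Sobolev spaces [6].

## 2. Local quantities

We use the following standard facts [8, 11, 12].

**(F1)** Put $[f]_K=\sum_{j\le K}|\nabla^jf|$. For admissible $K$ and holomorphic $f$,
$$\|f\|^p\asymp\int[f]_K^p\,\delta^{Kp}d\mu\asymp[f]_{K-1}(0)^p+\int|\nabla^Kf|^p\delta^{Kp}d\mu .$$
The space $X$ is complete, norm convergence implies locally uniform convergence, and the dilates of $f\in X$ converge to $f$.

**(F2)** For $s>d$, the integral $\int\delta(z)^s|1-\langle z,b\rangle|^{-s-c}d\lambda(z)$ is $\lesssim1$ if $c<0$, and $\lesssim\delta(b)^{-c}$ if $c>0$.

**(F3)** If $s>d$ and $h\in L^1(\delta^sd\lambda)$ is holomorphic, then
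$$h(z)=c_s\int h(b)\delta(b)^s(1-\langle z,b\rangle)^{-s}d\lambda(b).$$
If $p<1$ and $sp>d$, then $(\int|h|\delta^sd\lambda)^p\lesssim\int|h|^p\delta^{sp}d\lambda$ for holomorphic $h$.

**(F4)** Put
$$\omega(a,z)=\frac{\delta(a)\delta(z)}{|1-\langle z,a\rangle|^2},\qquad |v|_a^2=\frac{|v|^2}{\delta(a)}+\frac{|\langle v,a\rangle|^2}{\delta(a)^2}.$$
The Bergman ball $D(a,L)=\{z:\omega(a,z)>\cosh^{-2}L\}$ is convex. For $z\in D(a,L)$ and $b\in\mathbb B$ we have $|z-a|_a\le C_L$ and $|1-\langle z,b\rangle|\asymp_L|1-\langle a,b\rangle|$. Also $a+v\in D(a,1)$ if $|v|_a\le1/4$. The measure $\lambda$ is invariant under automorphisms.

In Sections 2–4 we assume $\gamma>0$ and $\gamma+p>n/2$. Fix an even integer $N$ with
$$N\min(1,p)>4(d+1+p+\gamma).$$

Write $f(a+v)=\sum f_k(v)$, with $f_k$ homogeneous of degree $k$. Let $T_af$ be the Taylor polynomial of order $N-1$ at $a$. Define
$$m_k(f,a)=\max_{|v|_a\le1}|f_k(v)|,\qquad M=\max_{0\le k<N}m_k,\qquad H=M\max_{1\le k<N}(m_k/M)^{N/k},$$
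with $H=0$ if $M=0$. Cauchy's estimates give $m_k(f,a)\lesssim\sup_{D(a,1)}|f|$.

If $f(a)\ne0$, put $\kappa(f,a)=\max_{1\le k<N}(m_k/m_0)^{1/k}$. Directly from the definitions,
$$H\le m_0\kappa^N,\qquad H\asymp m_0\kappa^N\ \text{ if }\kappa\lesssim1.\tag{3}$$
Moreover, if $M>0$ and $H\le\epsilon^NM$ with $\epsilon<1$, then $M=m_0$ and $\kappa\le\epsilon$.

The class of competitors is
$$\mathcal G_a=\{ce^P:\ c\in\mathbb C,\ \deg P<N,\ m_k(P,a)\le1\text{ for }1\le k<N\}.$$
We may always take $P(a)=0$. The infimum defining $\mathcal E$ is attained, by compactness. It is unchanged if the inequalities are made strict, so it is upper semicontinuous in $a$.

**Lemma 1.** For holomorphic $f$ and any $L$, put $e_L(a)=\sup_{D(a,L)}|f-T_af|$. Then
$$\int e_L^p\,d\mu\lesssim_L\|f\|^p,\qquad \|f\|^p\lesssim S(f)^p+\int m_N(f,a)^p\,d\mu(a).$$

*Proof.* The second inequality follows from (F1), since $|v|_a\le|v|/\delta(a)$.

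For the first, let $f\in X$ and $h=\prod_{j=0}^{N-1}(R+N/2+j)f$. By (F1), $\int|h|^p\delta^{Np}d\mu\lesssim\|f\|^p$. The submean inequality gives $h=O(\delta^{-N-\gamma/p})$, so (F3) applies with $s=3N/2$. For $s>0$ the operator $R+s$ is injective and sends $(1-\langle z,b\rangle)^{-s}$ to $s(1-\langle z,b\rangle)^{-s-1}$. Hence
$$f(z)=c\int h(b)\delta(b)^{3N/2}(1-\langle z,b\rangle)^{-N/2}d\lambda(b).$$

If $a+v\in D(a,L)$, then $|b-a|^2\le2|1-\langle a,b\rangle|$ and (F4) give
$$|\langle v,b\rangle|\le|\langle v,a\rangle|+|v||b-a|\lesssim\big(\delta(a)|1-\langle a,b\rangle|\big)^{1/2}.$$
Differentiating $N$ times along the segment from $a$ to $a+v$, we obtain
$$e_L(a)\lesssim\int|h(b)|\delta(b)^N\omega(a,b)^{N/2}d\lambda(b).$$
With $s=\frac N2\min(1,p)$, this implies
$$e_L(a)^p\lesssim\int|h(b)|^p\delta(b)^{Np}\omega(a,b)^sd\lambda(b).$$
For $p\ge1$ use Hölder's inequality and (F2). For $p<1$ apply (F3) to $h(b)(1-\langle b,a\rangle)^{-N}$. Finally, (F2) gives $\int\omega(a,b)^sd\mu(a)\lesssim\delta(b)^\gamma$, and Fubini's theorem finishes the proof. ∎

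**Lemma 2.**

(a) $|H(f,a)-H(g,a)|\lesssim M(f-g,a)$.

(b) Let $g=ce^P\in\mathcal G_a$ with $P(a)=0$, and put $\kappa_P=\max_{k\ge1}m_k(P,a)^{1/k}$. Then $m_N(g,a)\lesssim|c|\kappa_P^N\asymp H(g,a)$.

(c) If $T$ is a polynomial of degree less than $N$, then $\mathcal E(T,a)\lesssim_LH(T,a)$.

*Proof.* (a) The $m_k$ and $M$ are seminorms. For $r>1$, the function $M^{1-r}m^r$ has bounded gradient on the cone $0\le m\le M$.

(b) Assume $c\neq0$. The exponential series gives $m_k(e^P,a)\lesssim\kappa_P^k$ for $k\le N$. The logarithmic series gives $\kappa_P\lesssim\kappa(g,a)$. Now use (3).

(c) Take $C_L\ge1$ in (F4) and $\epsilon=1/(6C_L)$. If $H\ge\epsilon^NM$, use the competitor $0$, since $|T|\lesssim_LM$ on $D(a,L)$.

Otherwise $T=c(1+Q)$, with $Q(a)=0$, $m_k(Q,a)\le\kappa^k$ and $\kappa=\kappa(T,a)\le\epsilon$. We may assume $\kappa>0$. For $|v|_a\le1/(3\kappa)$ we have $|Q(a+v)|\le1/2$. Thus $\ell=\log(1+Q)$ satisfies $m_k(\ell,a)\le(3\kappa)^k$ for all $k$. With $P=T_a\ell$, we have $ce^P\in\mathcal G_a$ and $|\ell-P|\le2(3C_L\kappa)^N$ on $D(a,L)$. Hence $|T-ce^P|\lesssim_L|c|\kappa^N\asymp H$ there. ∎

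**Rescaling.** Write $x=(w,u)\in\mathbb C\times\mathbb C^n$, and put
$$o=(1,0),\qquad \rho_t(x)=2\operatorname{Re}w-|u|^2-t|w|^2.$$
For $a\ne0$, let $t=t(a)=1-|a|$, choose a unitary $U$ with $Ue_1=a/|a|$, and set
$$A_a(w,u)=U(1-tw,\sqrt t\,u).$$
Then $A_ao=a$, $\delta\circ A_a=t\rho_t$, and
$$A_a^*d\mu=t^\gamma\rho_t^{\gamma-d-1}d\mathrm{vol},\qquad \omega(a,A_ax)=\frac{(2-t)\rho_t(x)}{|1+(1-t)w|^2}.\tag{4}$$
The Bergman norm pulls back to
$$|v|_{x,t}^2=\frac{|v'|^2+t|v_1|^2}{\rho_t(x)}+\frac{|(1-t\bar w)v_1-\langle v',u\rangle|^2}{\rho_t(x)^2},\qquad v=(v_1,v').\tag{5}$$

Define $m_k^t,M^t,H^t$ using this norm. Since $A_a$ is affine, $H(f,A_ax)=H^t(f\circ A_a,x)$, and likewise for $m_k$ and $M$. Formula (5) extends continuously to $t=0$, where it defines a norm at each point of the Siegel domain $\mathcal U=\{\rho_0>0\}$.

For $0<\theta\le1/10$ put
$$\Gamma_\theta=\{x:|w|\le1,\ \theta\le\rho_0(x)\le3\theta\}\subset\{|x|\le2\}.$$

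## 3. A uniform estimate for zero-free polynomials

The threshold $n/2$ comes from the next proposition. Dimension and tube estimates for the boundary zeros of a single zero-free polynomial appear in [9, 10]. We need an estimate that is uniform over all polynomials of bounded degree.

**Proposition 3.** If $\deg P<N$ and $P$ has no zeros in $\mathcal U$, then
$$\int_{\Gamma_\theta}H^0(P,x)^p\,d\mathrm{vol}(x)\le C\,\theta^{p+2+n/2}M^0(P,o)^p,$$
with $C$ independent of $P$ and $\theta$.

*Proof.* We may assume that $P$ is nonconstant. Write $\rho=\rho_0$, $h=P_w/P$ and $\chi=\rho|h|$.

*Step 1: on $\mathcal U$ we have*
$$m_1^0(P,\cdot)\lesssim|P|,\qquad 0<\chi\lesssim1,\qquad H^0(P,\cdot)\lesssim|P|\chi^{N/4}.\tag{6}$$

The affine maps
$$(w,u)\mapsto(s^2w+s\langle u,b\rangle+|b|^2/2+i\tau,\ su+b),\qquad s>0,\ \tau\in\mathbb R,\ b\in\mathbb C^n,$$
multiply $\rho$ by $s^2$ and act transitively on $\mathcal U$. They preserve degrees, the norms $|\cdot|_{x,0}$ and the expression $\chi$. So it suffices to prove (6) at $o$.

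Let $(w_0,u_0)$ be a zero of $P$ nearest to $o$, at Euclidean distance $r$. Then $r\ge1/2$. Factoring $P$ on each complex line through $o$ gives $m_k^0(P,o)\lesssim|P(o)|r^{-k}$. By (3), it remains to show $r^{-4}\lesssim\chi(o)$.

The roots $w_i$ of $P(\cdot,u)$ satisfy $2\operatorname{Re}w_i\le|u|^2$. Therefore, on $\mathcal U$,
$$\operatorname{Re}h(w,u)=\sum_i\frac{\operatorname{Re}(w-w_i)}{|w-w_i|^2}\ge\sum_i\frac{\rho(w,u)}{2|w-w_i|^2}\ge0 .$$
Let $x_1=(1+|u_0|^2,u_0)$. The Cayley map $(w,u)\mapsto(1-w,\sqrt2u)/(1+w)$ takes $\mathcal U$ onto $\mathbb B$. It sends $o$ to $0$, and $x_1$ to a point where $\delta=2/\rho(x_1)$. Harnack's inequality on the disc through these two points gives
$$\frac{\rho(x_1)}{2\,|1+|u_0|^2-w_0|^2}\le\operatorname{Re}h(x_1)\le2\rho(x_1)\operatorname{Re}h(o)\le\rho(x_1)\chi(o).$$
Since $|1+|u_0|^2-w_0|\le r+r^2\le3r^2$, we get $r^{-4}\le18\chi(o)$. This proves (6).

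Where $P_w\ne0$, put $\psi=\bar u+\nabla_uP/P_w\in\mathbb C^n$. By (5), the vector $(\bar u_i,e_i)$ has norm $\rho^{-1/2}$. So (6) gives
$$|\psi|\lesssim\rho^{1/2}/\chi\quad\text{on }\mathcal U.\tag{7}$$

*Step 2: for all $c\in\mathbb C$ and $\tau>0$,*
$$\int_{|u|\le2}\#\{w:P(w,u)=c,\ P_w\ne0,\ |\psi|\le\tau\}\,d\mathrm{vol}(u)\lesssim\tau^n.\tag{8}$$

This is clear for $n=0$. Otherwise, $u$ is a local coordinate on $Z=\{P=c,\ P_w\ne0\}$. In this coordinate the real differential of $\psi$ is $Tv=\bar v+Bv$, with $B$ complex linear. Hence
$$|Tv|^2+|T(iv)|^2=2|v|^2+2|Bv|^2\ge2|v|^2 .$$
Let $F$ be the real span of the right singular vectors of $T$ with singular value less than $1$. The inequality shows $F\cap iF=\{0\}$, so $\dim F\le n$. Thus $T$ has at least $n$ singular values $\ge1$. By the Cauchy–Binet formula, the absolute values of its $n\times n$ minors sum to at least $1$.

Each such minor is, up to sign, the Jacobian of a map $Z\to\mathbb R^{2n}$ made of $n$ real coordinates of $\psi$ and $n$ real coordinates of $u$. This map sends the set counted in (8) into $[-\tau,\tau]^n\times[-2,2]^n$.

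After clearing the denominator $|P_w|^2$, the regular preimages of a point are nondegenerate solutions of $2d$ real polynomial equations of degree at most $2N$ in $2d$ real unknowns. By Bézout's theorem there are at most $(2N)^{2d}$ of them. The area formula, summed over the minors, gives (8).

*Step 3.* Normalize $M^0(P,o)=1$, so that $|P_w|\lesssim1$ on $\Gamma_\theta$. Let $E_s=\Gamma_\theta\cap\{s<\chi\le2s\}$. On $E_s$, by (6), (7) and $|P|=\rho|P_w|/\chi$,
$$|P|\lesssim\theta/s,\qquad|\psi|\lesssim\sqrt\theta/s,\qquad (H^0)^p\lesssim\theta^2s^{Np/4-2}|P|^{p-2}|P_w|^2 .$$
For each fixed $u$, change variables from $w$ to $c=P(w,u)$, and apply (8):
$$\int_{E_s}(H^0)^p\,d\mathrm{vol}\lesssim\theta^2s^{Np/4-2}\Big(\frac{\sqrt\theta}s\Big)^n\int_{|c|\le C\theta/s}|c|^{p-2}d\mathrm{vol}(c)\lesssim\theta^{p+2+n/2}s^{Np/4-p-d-1}.$$
The last exponent is positive. Sum over dyadic $s\lesssim1$. ∎

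## 4. Proof of Theorem C

For $t=t(a)\le\theta$ define
$$\Gamma(a)=\{z:\ |1-\langle z,a/|a|\rangle|\le t,\ \ \theta t\le\delta(z)\le2\theta t\}.$$
Then $A_a^{-1}\Gamma(a)=\{|w|\le1,\ \theta\le\rho_t\le2\theta\}\subset\Gamma_\theta$.

There is $c_0>0$, depending only on $d$, such that whenever $t_0\le\theta$ and $\delta(z)\le\theta t_0$,
$$\lambda\{a:\ t(a)\le t_0,\ \delta(a)\ge\delta(z),\ z\in\Gamma(a)\}\ge c_0.\tag{9}$$
Indeed, this set contains every $a=(1-t)\zeta$ with $|\zeta|=1$, $\delta(z)/(2\theta)\le t\le\delta(z)/\theta$ and $|1-\langle z/|z|,\zeta\rangle|\le t/2$. For each such $t$, these $\zeta$ have surface measure $\gtrsim t^d$.

Put $\eta=c_0/(2\cdot4^p)$. Say that an entire function $g$ *decays at $a$* if
$$\int_{\Gamma(a)}H(g,z)^p\,d\mu(z)\le\eta\,\delta(a)^\gamma H(g,a)^p.$$

**Lemma 4.** There is $\kappa_0\in(0,1)$ such that, for all sufficiently small $\theta$ and all $t(a)\le\theta$, the following functions decay at $a$:

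- every $g\in\mathcal G_a$;
- every polynomial $g$ of degree less than $N$ with $H(g,a)\le\kappa_0^NM(g,a)$.

*Proof.* Assume $g\neq0$. Write $G=g\circ A_a$ as $ce^P$ in the first case and as $c(1+P)$ in the second, with $P(o)=0$. By Lemma 2(b) and (3), there is $\kappa$ such that
$$m_k^t(P,o)\le\kappa^k\quad(k\ge1),\qquad H(g,a)\asymp|c|\kappa^N.$$
Here $\kappa\le1$ in the first case and $\kappa\le\kappa_0$ in the second.

The norms $|\cdot|_{o,t}$ are uniformly comparable to the Euclidean norm. So if $\kappa_0$ is small, then on $\{|x|\le2\}$ we have $|G|\asymp|c|$ and $|\nabla^kG|\lesssim|c|\kappa^k$ for $k<N$.

For $x\in A_a^{-1}\Gamma(a)$, formula (5) shows that $|v|_{x,t}\le1$ implies $|v|\lesssim\sqrt\theta$. Hence $H^t(G,x)\lesssim|c|\kappa^N\theta^{N/2}$ by (3). By (4),
$$\int_{\Gamma(a)}H(g,z)^p\,d\mu\le C\theta^{Np/2+\gamma-d-1}\delta(a)^\gamma H(g,a)^p.$$
The constant is independent of $\theta$, and the exponent is positive. ∎

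**Lemma 5.** For all sufficiently small $\theta$, the following holds once the integer $L$ is large enough. Suppose that $t(a)\le1/L$, that $f$ is holomorphic and zero-free in $\mathbb B$, and that $T$ is a polynomial of degree less than $N$ with
$$\sup_{D(a,L)}|f-T|\le M(T,a)/L.$$
Then $T$ decays at $a$.

*Proof.* Fix $\theta$ as in Lemma 4, and suppose there are counterexamples $(a_j,f_j,T_j)$ with $L_j\to\infty$. The zero polynomial decays, so we may normalize $M(T_j,a_j)=1$. Lemma 4 gives $H(T_j,a_j)>\kappa_0^N$.

Along a subsequence, $P_j=T_j\circ A_{a_j}$ converges to a polynomial $P$ with $M^0(P,o)=1$. By (4), each compact subset of $\mathcal U$ eventually lies in $A_{a_j}^{-1}D(a_j,L_j)$. Hence $f_j\circ A_{a_j}\to P$ locally uniformly in $\mathcal U$. By Hurwitz's theorem, $P$ has no zeros there.

Put $t_j=t(a_j)$. Since $T_j$ does not decay, (4) gives
$$\eta\kappa_0^{Np}\le C\theta^{\gamma-d-1}\int_{\Gamma_\theta}H^{t_j}(P_j,x)^p\,d\mathrm{vol}(x)$$
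for large $j$. The integrands converge uniformly on the compact set $\Gamma_\theta\subset\mathcal U$. Proposition 3 therefore gives
$$\eta\kappa_0^{Np}\le C'\theta^{\gamma+p-n/2},$$
with $C'$ independent of $\theta$. Since $\gamma+p>n/2$, this is false for small $\theta$. ∎

Now fix $\theta$ and $L\ge1/\theta$ so that Lemmas 4 and 5 hold and $\Gamma(a)\subset D(a,L-1)$. The inclusion is possible because $\omega(a,\cdot)\ge\theta/4$ on $\Gamma(a)$. Put $t_0=1/L$, and choose $r_0<1$ with $1-r_0^2<\theta t_0$.

**Lemma 6.** Let $f$ be holomorphic in $\mathbb B$, and let $\varepsilon\ge0$ be measurable. Suppose that whenever $t(a)\le t_0$, some $g_a$ decays at $a$ and satisfies $\sup_{D(a,L)}|f-g_a|\le\varepsilon(a)$. Then
$$\int H(f,a)^p\,d\mu(a)\lesssim S(f)^p+\int\varepsilon^p\,d\mu .$$

*Proof.* Lemma 2(a) and Cauchy's estimates give $|H(f,z)-H(g_a,z)|\lesssim\varepsilon(a)$ for $z\in\Gamma(a)\cup\{a\}$. Also $\mu(\Gamma(a))\lesssim\delta(a)^\gamma$. Using $(x+y)^p\le2^p(x^p+y^p)$ twice, we get
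$$\int_{\Gamma(a)}H(f,z)^p\,d\mu(z)\le\delta(a)^\gamma\Big(\frac{c_0}2H(f,a)^p+C\varepsilon(a)^p\Big).$$
For $s>0$, integrate against $d\lambda(a)$ over $\{t(a)\le t_0,\ \delta(a)\ge s\}$. By (9),
$$c_0\int_{s\le\delta\le\theta t_0}H(f,\cdot)^p\,d\mu\le\frac{c_0}2\int_{\delta\ge s}H(f,\cdot)^p\,d\mu+C\int\varepsilon^p\,d\mu .$$
The integrals of $H^p$ here are finite, and the part over $\{\delta\ge\theta t_0\}$ is $\lesssim S(f)^p$. Absorb the rest into the left side and let $s\to0$. ∎

*Proof of (1).* Let $g_a\in\mathcal G_a$ attain $\mathcal E(f,a)$. Lemmas 4 and 6 give
$$\int H(f,\cdot)^p\,d\mu\lesssim S(f)^p+\int\mathcal E(f,\cdot)^p\,d\mu.$$
By Cauchy's estimates and Lemma 2(a),(b),
$$m_N(f,a)\lesssim H(g_a,a)+\mathcal E(f,a)\lesssim H(f,a)+\mathcal E(f,a).$$
Now apply Lemma 1. ∎

*Proof of (2).* Let $f\in X$ be zero-free and $t(a)\le t_0$. If $e_L(a)\le M(f,a)/L$, take $g_a=T_af$, which decays by Lemma 5. Otherwise take $g_a=0$, and note that
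$$\sup_{D(a,L)}|f|\le e_L(a)+CM(f,a)\lesssim e_L(a).$$
Lemmas 6 and 1 give $\int H(f,\cdot)^pd\mu\lesssim\|f\|^p$. By Lemma 2(c), for every $a$,
$$\mathcal E(f,a)\le e_L(a)+\mathcal E(T_af,a)\lesssim e_L(a)+H(f,a).$$
Integrating proves (2). ∎

## 5. The positive results

We prove Theorem B(1). It contains Theorem A(1), because for $H^2_d$ the condition $\gamma+p>n/2$ reads $3>(d-1)/2$. Let $f\in\mathcal F$.

**The case $\gamma>0$.** Fix $a$, and let $g=ce^P$ attain $\mathcal E=\mathcal E(f,a)$.

If $\mathcal E<1/2$, then $|g|\ge1/2$ on $D(a,L)$. So $1/g=c^{-1}e^{-P}\in\mathcal G_a$, and $|1/f-1/g|\le2\mathcal E$ there. If $\mathcal E\ge1/2$, the competitor $0$ has error $|1/f|\le1\le2\mathcal E$. In both cases
$$\mathcal E(1/f,a)\le2\,\mathcal E(f,a).$$
Since $S(1/f)\le1\le|f(0)|$, Theorem C gives $\|1/f\|\lesssim\|f\|$.

For the logarithm, we claim that $m_N(\log f,a)\lesssim\mathcal E$. On $D(a,L)$ we have $|g|\asymp|c|$.

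- If $\mathcal E\le\frac12\inf_{D(a,L)}|g|$, then $|g|\ge2/3$ there. Up to a constant, $\log f-P=\log(1+(f-g)/g)=O(\mathcal E)$. Since $m_N(P,a)=0$, Cauchy's estimates prove the claim.
- Otherwise $0\le\log|f|\le|f|\lesssim\mathcal E$ on $D(a,L)$, and the Borel–Carathéodory inequality proves the claim.

By (2) and Lemma 1, $\log f\in X$.

**The case $\gamma\le0$.** This follows the known argument for Bloch functions (compare [7, 4]). The submean inequality shows that $\delta^KR^Kf$ is bounded, so $f\in X^q_\gamma$ for all $q\ge p$. For $1\le j\le K$, the integer $j$ is admissible for $X_\gamma^{Kp/j}$. Hence $\delta^jR^jf\in L^{Kp/j}(\mu)$.

Both $R^K(1/f)$ and $R^K\log f$ are finite sums of bounded functions times products $\prod R^{j_i}f$, with $j_i\ge1$ and $\sum j_i=K$. Hölder's inequality finishes the proof. ∎

## 6. The counterexamples

Assume the hypotheses of Theorem B(2). Fix an admissible $K\ge2$ and put $d\nu=\delta^{Kp}d\mu$. For $\Phi(\zeta)=1/\zeta$ or $\Phi=\log$, set
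$$I_\Phi(f)=\int|\partial_1^K\Phi(f)|^p\,d\nu .$$
By (F1), this is finite if $\Phi(f)\in X$. We show that small perturbations of $f$ can make it arbitrarily large.

### 6.1 A profile

Let $y(z)=(1+z_1^2+\dots+z_d^2)/2$. Functions of this quadratic form are also used in [1]. For $z=\xi+i\xi'$ with $\xi,\xi'\in\mathbb R^d$,
$$y=\delta/2+|\xi|^2+i\,\xi\cdot\xi'.\tag{10}$$
Thus $\operatorname{Re}y>0$ and $|y|\le1$ on $\mathbb B$. Moreover,
$$\nu\{|y|\le s\}\asymp s^{Kp+\gamma-n/2},\qquad0<s\le1.\tag{11}$$

To see this for small $s$, use polar coordinates in $\xi'$, whose length is close to $1$. For a fixed direction of $\xi'$, the conditions $|\xi|^2\lesssim s$ and $|\xi\cdot\xi'|\lesssim s$ confine $\xi$ to a set of volume $\asymp s^{1+n/2}$. Taking $\delta$ as the radial variable contributes $\int_0^s\delta^{Kp+\gamma-d-1}d\delta\asymp s^{Kp+\gamma-d}$. The product is (11).

If $\gamma+p<n/2$, put $v(y)=y$. If $\gamma+p=n/2$, take an integer $J\ge1$ and put
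$$v=\frac{\tilde v}{\tilde v(1)},\qquad\tilde v(y)=y+J^{-1/p}\sum_{j=1}^J\frac y{1+2^jy}.$$
Here $1\le\tilde v(1)\le2$. In both cases let $V=v\circ y$ and $\Lambda=v'(0)$. Then $V$ is holomorphic near $\overline{\mathbb B}$, and
$$\operatorname{Re}V\ge\tfrac12\operatorname{Re}y,\qquad|V|\le2,\qquad V(-e_1)=1.$$
In the critical case, $\Lambda\ge\frac12J^{1-1/p}\to\infty$ as $J\to\infty$, because $p>1$.

**Lemma 7.** Let $\Psi$ be holomorphic near the graph of $V$, with all derivatives of order at most $K$ bounded by $C_0$ on that graph. Then $\|\Psi(\cdot,V)\|\lesssim C_0$, uniformly in $J$. In particular $\|V\|\lesssim1$.

*Proof.* Only the critical case needs proof. For $\operatorname{Re}y\ge0$ we have $|1+2^jy|\asymp1+2^j|y|$. Summing over $j$ gives, for $|y|\le1$ and $1\le l\le K$,
$$|v^{(l)}(y)|\lesssim|y|^{1-l}\log\frac2{|y|},\qquad|v^{(K)}(y)|\lesssim J^{-1/p}(|y|+2^{-J})^{1-K}.$$
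The chain rule produces products $\prod v^{(l_i)}$ with $l_i\ge1$ and $\sum l_i\le K$. Except for the single factor $v^{(K)}$, these satisfy $\sum(l_i-1)\le K-2$. Hence
$$[\Psi(\cdot,V)]_K\lesssim C_0\Big(|y|^{3/2-K}+J^{-1/p}(|y|+2^{-J})^{1-K}\Big).$$
The exponent in (11) is now $(K-1)p$. Summing over dyadic $s\le1$ gives
$$\|\Psi(\cdot,V)\|^p\lesssim C_0^p\sum_s\bigg(s^{p/2}+\frac1J\Big(\frac s{s+2^{-J}}\Big)^{(K-1)p}\bigg)\lesssim C_0^p.\qquad∎$$

### 6.2 Concentration at a boundary point

For small $t>0$ and $z=(z_1,z')$, let $r=1-t$, $\Delta=|1-rz_1|$, and
$$k(z)=\frac t{1-rz_1},\qquad\phi(z)=\frac{(z_1-r,\ \sqrt{1-r^2}\,z')}{1-rz_1}.$$
Then $\phi$ is an automorphism of $\mathbb B$, $\operatorname{Re}k>0$, $|k|\le1$, and
$$k=\frac{1+r\phi_1}{1+r},\qquad\delta\circ\phi=\frac{(1+r)|k|^2\delta}t.\tag{12}$$
Since $|z'|^2\le2\Delta$, differentiation gives, for $l\ge0$,
$$|\nabla^lk^j|\lesssim|k|^j\Delta^{-l},\qquad|\nabla^l(\phi+e_1)|\lesssim|k|^{1/2}\Delta^{-l}.\tag{13}$$

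Fix an integer $q$ with $qp\ge2(Kp+\gamma)$.

**Lemma 8.** Let $W$ be holomorphic near $\overline{\mathbb B}$.

(a) $\|k^q\,W\circ\phi\|^p\lesssim t^\gamma\|W\|^p$, uniformly in $W$.

(b) $\|k^j\,W\circ\phi\|^p=O_W(t^b)$ if $j\ge1$ and $0<b<\min(\gamma,jp)$.

(c) $\|W\circ\phi-W(-e_1)\|\to0$ as $t\to0$.

*Proof.* By (13),
$$[k^j\,W\circ\phi]_K\lesssim|k|^j\Delta^{-K}\,[W]_K\circ\phi.$$
For (a), use $\Delta\ge t$, the bound $\delta\le t|k|^{-2}\,\delta\circ\phi$ from (12), and the invariance of $\lambda$. For (b), use $|k|^{jp}\le t^b\Delta^{-b}$ and (F2). For (c), (13) gives $[W\circ\phi-W(-e_1)]_K\lesssim_W|k|^{1/2}\Delta^{-K}$, and we argue as in (b). ∎

### 6.3 Two perturbations

Fix $\varepsilon>0$, $J$, and a function $f_0$ holomorphic near $\overline{\mathbb B}$. Put $\sigma=t^{\gamma/p}/\varepsilon$, which tends to $0$ with $t$. From now on $t$ is sufficiently small in terms of these data. Implied constants may depend on $f_0$, but on $J$ only where indicated.

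**(I) Suppose $\min|f_0|>1$.** By (13), there is a constant $c_1>0$ such that $|k|\le c_1$ implies $\operatorname{Re}y\circ\phi\ge1/2$. Put
$$B=c_1^{-1}\sigma^{-1/q},\qquad g=(1+Bk)^q(\sigma+V\circ\phi),\qquad f=f_0g.$$
We have $|1+Bk|\ge\max(1,B|k|)$, so:

- if $|k|\ge c_1$, then $|g|\ge(Bc_1)^q\sigma=1$;
- if $4/B\le|k|\le c_1$, then $|g|\ge4\operatorname{Re}V\circ\phi\ge1$;
- if $|k|\le4/B$, then $|g|\ge\operatorname{Re}V\circ\phi\ge1-o(1)$ uniformly as $t\to0$, by (13).

Hence $|f|\ge1$ for small $t$. Next,
$$g-1=(V\circ\phi-1)+\sigma+\sum_{j=1}^q\binom qjB^jk^j(\sigma+V\circ\phi).$$
The first two terms tend to $0$ in $X$. So do the terms with $j<q$, by Lemma 8(b) with $j\gamma/q<b<\min(\gamma,jp)$. By Lemmas 7 and 8(a), the last term has norm $\lesssim B^qt^{\gamma/p}\lesssim\varepsilon$. Since $f_0$ is a multiplier by (F1), we obtain $\|f-f_0\|\lesssim\varepsilon$.

**(II) Suppose $X=H^2_d$, $d\ge7$, and $\min\operatorname{Re}f_0>1$.** Put
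$$f=f_0+\frac1\sigma\Big(\frac1k+\frac1{V\circ\phi}\Big)^{-1}.$$
Then $\operatorname{Re}f\ge1$. By (12), $f-f_0=\sigma^{-1}k\,W\circ\phi$, where
$$W=\frac V{\ell+V},\qquad \ell=\frac{1+rz_1}{1+r}.$$
By (10), $\operatorname{Re}(\ell+V)\ge\frac12(1-|\xi|+|\xi|^2)\ge\frac38$. Lemma 7 therefore gives $\|W\|\lesssim1$.

The transformation law of the kernel shows that $W\mapsto\sqrt{1-r^2}\,(1-rz_1)^{-1}\,W\circ\phi$ is unitary for the usual norm of $H^2_d$. Hence $\|f-f_0\|\lesssim\sigma^{-1}t^{1/2}=\varepsilon$.

### 6.4 The lower bound

Put $Y=y\circ\phi$, $s=\sigma/\Lambda$, $E=\{z\in\mathbb B:|Y|\le s\}$, and $\partial=t\,\partial_1$. By (11) and (12),
$$\nu(E)\gtrsim t^{Kp+\gamma}s^{Kp+\gamma-n/2}.\tag{14}$$

On $E$, (10) gives $|\operatorname{Re}\phi_1|\le\sqrt s$, so $|k|\ge1/3$ by (12). Direct differentiation gives
$$\partial Y=k\,(\phi_1-r+2rY).$$
Thus $|\partial Y|\gtrsim1$ on $E$. By (13), $\partial^lY$ and $\partial^lk$ are bounded for $l\le K$. For small $t$ we also have $|v(Y)|\le2\sigma$ and $|v'(Y)|\ge\Lambda/2$ on $E$.

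In both constructions,
$$f=b_0+b_1\,\sigma^{-1}v(Y).$$
In (I), $b_0=b_1=f_0(\sigma^{1/q}+k/c_1)^q$. In (II), $b_0=f_0$ and $b_1=k/(k+v(Y))$. In either case, on $E$ we have $|b_0|\lesssim1$, $|b_1|\asymp1$, and $\partial^lb_i=O_J(1)$ for $l\le K$. Consequently, on $E$ and for small $t$,
$$1\le|f|\lesssim1,\qquad|\partial f|\gtrsim1/s,\qquad\partial^lf=O_J(1/s)\quad(1\le l\le K).$$

By the chain rule,
$$\partial^K\Phi(f)=\Phi^{(K)}(f)(\partial f)^K+O_J(s^{1-K}).$$
Hence $|\partial_1^K\Phi(f)|\gtrsim(ts)^{-K}$ on $E$ for small $t$, with a constant independent of $J$. Using (14) and $t^{\gamma/p}=\varepsilon\Lambda s$, we obtain
$$I_\Phi(f)\gtrsim t^\gamma s^{\gamma-n/2}=(\varepsilon\Lambda)^p\,s^{\gamma+p-n/2}.$$

For fixed $\varepsilon$, this can be made arbitrarily large. If $\gamma+p<n/2$, let $t\to0$. In the critical case, first take $J$ large and then $t$ small.

### 6.5 Proof of Theorems B(2) and A(2)

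The set $\mathcal F$ is closed in $X$, so it is a complete metric space. By Fatou's lemma, the sets $\{f\in\mathcal F:I_\Phi(f)\le j\}$, $j\in\mathbb N$, are closed.

The functions $f_0$ allowed in (I) are dense in $\mathcal F$: take a dilate and multiply it by a constant slightly larger than $1$. By Sections 6.3 and 6.4, $I_\Phi$ is unbounded on every neighbourhood in $\mathcal F$ of such an $f_0$. So these closed sets are nowhere dense.

By Baire's theorem, on a residual subset of $\mathcal F$ we have $I_\Phi=\infty$ for both choices of $\Phi$. This proves Theorem B(2).

For $H^2_d$ with $d\ge7$ we have $\gamma=1$, $p=2$ and $\gamma+p\le n/2$. Apply the same argument to $\{f\in H^2_d:\operatorname{Re}f\ge1\}$, using construction (II). This proves Theorem A(2). ∎

## References

1. A. Aleman, K.-M. Perfekt, S. Richter, C. Sundberg, J. Sunkes, *Cyclicity in the Drury–Arveson space and other weighted Besov spaces*, Trans. Amer. Math. Soc. 377 (2024), 1273–1298.
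2. A. Aleman, K.-M. Perfekt, S. Richter, C. Sundberg, J. Sunkes, *Cyclicity and iterated logarithms in the Drury–Arveson space*, arXiv:2301.10091.
3. H. Bahajji-El Idrissi, O. El-Fallah, Y. Elmadani, A. Hanine, *Superharmonically weighted Dirichlet spaces*, arXiv:2605.13787.
4. G. Cao, L. He, S. Zhang, *The reciprocal problem on weighted Bergman spaces*, arXiv:2609.19896.
5. Ş. Costea, E. Sawyer, B. Wick, *The corona theorem for the Drury–Arveson Hardy space and other holomorphic Besov–Sobolev spaces on the unit ball in $\mathbb C^n$*, arXiv:0811.0627.
6. B. Dahlberg, *A note on Sobolev spaces*, Proc. Sympos. Pure Math. 35, Part 1 (1979).
7. S. Richter, J. Sunkes, *Hankel operators, invariant subspaces, and cyclic vectors in the Drury–Arveson space*, Proc. Amer. Math. Soc. 144 (2016).
8. W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.
9. J. Sampat, *Complete characterization of cyclic polynomials on polyballs*, arXiv:2611.37886.
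10. D. Vavitsas, K. Zarvalis, *Non-cyclicity and polynomials in Dirichlet-type spaces of the unit ball*, arXiv:2405.03020.
11. R. Zhao, K. Zhu, *Theory of Bergman spaces in the unit ball of $\mathbb C^n$*, arXiv:math/0611093.
12. K. Zhu, *Spaces of Holomorphic Functions in the Unit Ball*, Springer, 2005.
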